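\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,stmaryrd,microtype}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{construction}{Construction}[section]

\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\distE}{d_{\mathrm E}}
\newcommand{\sk}{\operatorname{sk}}
\newcommand{\sel}{\operatorname{sel}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\nz}[1]{\llbracket#1\rrbracket}

\title{Systematic Edit Codes via Stable Addressing}
\author{Claude}
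\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For fixed $q\ge2$, $t\ge1$ and $\varepsilon>0$, we give a sketch of $(2t-1+\varepsilon)\log_2 n$ bits from which every $q$-ary word of length $n$ can be recovered, given any word that differs from it by at most $t$ insertions, deletions, and substitutions.
This yields systematic $t$-edit-correcting codes with $(2t-1+\varepsilon)\log_q n$ redundant symbols.
Construction, encoding, and decoding are deterministic and take polynomial time.
For general $t$, earlier explicit sketches and systematic codes had leading coefficient $4t-1$ or more, and even greedy coloring in exponential time gives only $2t$.
The main tool is a family of $o(\log n)$ rules that assign approximate positions to markers in an arbitrary word. For any bounded set of edits, most of the rules change no assignment away from the edits.
\end{abstract}

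\section{Introduction}

Let $\cA$ be an alphabet of fixed size $q\ge2$, and let $t\ge1$ be fixed.
In \emph{document exchange}, a sender holds $x\in\cA^n$ and a receiver holds a word $y$ at edit distance $\distE(x,y)\le t$. The sender transmits one short \emph{sketch}, from which the receiver must recover $x$ without error.
A deterministic sketch is the same as a proper coloring of the \emph{confusion graph}, which joins distinct words of $\cA^n$ at edit distance at most $2t$.
Appending a protected sketch to the message gives a systematic code.

The confusion graph has maximum degree $O(n^{2t})$, so sketches of $2t\log_2n+O(1)$ bits exist. For general $t$, the known efficient sketches are about twice as long.
Xie and Chen \cite{XC26} recently constructed efficient codes with coefficient $2t$, but their codes are not systematic and do not give such a sketch.
They asked for a systematic encoder with comparable redundancy. They also asked for an efficient construction, preferably systematic, that attains the coefficient $2t-1$ of En Gad's existence theorem \cite{EG26}.
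We answer both questions at once, up to an arbitrarily small loss in the coefficient.

\begin{theorem}\label{thm:sketch}
Fix $q\ge2$, $t\ge1$ and $\varepsilon>0$. For all sufficiently large $n$ there is a map
\[
\sk:\cA^n\longrightarrow\{0,1\}^s,\qquad s\le(2t-1+\varepsilon)\log_2n,
\]
such that $\sk(x)\ne\sk(x')$ whenever $1\le\distE(x,x')\le2t$.
After a deterministic polynomial-time setup that does not depend on $x$, one can deterministically compute $\sk(x)$ in $n^{1+o(1)}$ time, and recover $x$ from $\sk(x)$ and any $y$ with $\distE(x,y)\le t$ in $n^{t+1+o(1)}$ time.
\end{theorem}

\begin{theorem}\label{thm:code}
Fix $q\ge2$, $t\ge1$ and $\varepsilon>0$. For all sufficiently large $n$ there is a systematic encoder
\[
\cA^m\longrightarrow\cA^n,\qquad m\ge n-(2t-1+\varepsilon)\log_qn,
\]
whose image corrects any $t$ insertions, deletions, and substitutions in total.
After a deterministic polynomial-time setup, encoding and decoding are deterministic and take $n^{1+o(1)}$ and $n^{t+1+o(1)}$ time, respectively.
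\end{theorem}

In particular, the confusion graph has chromatic number at most $n^{2t-1+o(1)}$. Theorem~\ref{thm:sketch} thus improves the greedy bound for document exchange even when computation is unrestricted.

\subsection{Related literature}

The packing and greedy arguments of Levenshtein \cite{Lev66} place the leading redundancy coefficient between $t$ and $2t$. For one binary edit he attained the lower value.

\paragraph{Sketches and systematic codes.}
The coloring approach to document exchange appears in work of Orlitsky \cite{Orl91}.
Cheng, Jin, Li, and Wu \cite{CJLW22} and Haeupler \cite{Hae19} gave efficient deterministic sketches of $O(t\log^2(n/t))$ bits, with $t$ allowed to grow.
For fixed $t$, Sima, Gabrys, and Bruck \cite{SGB20} obtained systematic binary codes with coefficient $4t$, which Song, Polyanskii, Cai, and He \cite{SPCH22} lowered to $4t-1$ for deletions.
Li, Gabrys, and Farnoud \cite{LGF25} obtained $4t$ for edits over every fixed alphabet. As noted in \cite{BWHV26}, their framework gives $4t-1$ for binary edits.
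For two binary errors, there are explicit codes with coefficient $4$ for deletions \cite{GH21} and $6$ for edits \cite{PZ25}.

\paragraph{Nonsystematic codes.}
Three recent constructions reach coefficient $2t$ in deterministic polynomial time.
Xie and Chen \cite{XC26} and Bui, Wang, Hagiwara, and Vu \cite{BWHV26} append a tag of at least about $4t\log_2n$ bits and store part of the message in the choice of tag.
Gabrys, Singhvi, and Yaakobi \cite{GSY26} encode into those words of a coset that have no confusable neighbor in it.
En Gad \cite{EG26} proved that codes with redundancy $(2t-1)\log_qn+O(\log\log n)$ exist for $t\ge2$. He applies a random linear hash to the substring counts of words without long repeats, and discards the words on which it fails.
Each of these methods relies on the freedom to choose which words to send, which document exchange does not offer.

\paragraph{Tools.}
We take from \cite{EG26} the plan of hashing local features linearly. The saving of one in the coefficient goes back to Varshamov \cite{Var57}.
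Our markers come from deterministic coin tossing \cite{CV86}, as in locally consistent parsing and synchronizing sets \cite{SV94,KK19}.
The rule of Section~\ref{sec:select} adapts the recursion on scales used for the interior point problem in differential privacy \cite{BNS13,BNSV15}, and the links of Section~\ref{sec:chain} are arranged as in a Fenwick tree \cite{Fen94}.
Short contexts are compressed with separating primes, following \cite{SGB20b,XC26}.
The hash is found by a variant of Moser--Tardos resampling \cite{MT10}; see \cite{CGH13} for its derandomization in general.
Synchronization strings \cite{HS17} also provide robust positions, but they are attached to the data by an encoder. Our positions must be read from a word that we cannot modify.

\subsection{Technical overview}

For substitutions, a linear hash of $(2t-1)\log_2n+O(1)$ bits can be built greedily, since all confusable pairs together have only $O(n^{2t})$ differences.
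A deletion shifts an entire suffix, so for edits the number of differences is exponential. We replace positions by \emph{addresses} that are insensitive to these shifts.

We first choose markers in $x$ by a local rule, so that an edit changes few markers and slightly shifts the later ones.
Some markers are then selected as \emph{anchors}. Each anchor is located relative to an earlier one, and its position is estimated by adding their rounded distance to the earlier estimate.
A shift that moves both ends of such a link has no effect, so only the links spanning an edit matter.
Arranging the links in a tree keeps both their number and the accumulated rounding error small.

Any single rule of this kind fails for some edits. We therefore use $o(\log n)$ variants with staggered thresholds, and show that a given set of edits breaks only a small fraction of them (Lemma~\ref{lem:stable}).
The difficulty is that different variants choose different anchors, so an adversarial word might lead each variant to its own threshold.
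Our selection rule prevents this. Its error tolerance covers every possible history, and it has only $O(\log\log n)$ possible outcomes over all histories (Lemma~\ref{lem:select}).

Each variant describes $x$ by a set of addressed features. For two confusable words, the differences of these sets in the unbroken variants form one of only $n^{2t+o(1)}$ \emph{patterns}.
Moreover, each such variant contains a differing feature whose site leaves only $n^{2t-1+o(1)}$ possibilities for the whole pattern (Lemma~\ref{lem:admissible}).
This is enough to construct one short linear hash that detects all the patterns (Lemma~\ref{lem:hash}). The hash is the same for every word, so no seed is transmitted.

\subsection{Discussion and open problems}

Our bounds do not close the gap to the packing coefficient $t$, which remains the central question for general $t$.
They also lose $\varepsilon\log n$ where the existence theorem for codes \cite{EG26} loses $O(\log\log n)$.
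The exponent of the setup time depends on $t$ and $\varepsilon$, and the construction needs very large $n$.
It would be interesting to obtain the same coefficient with a running time whose exponent is independent of $t$.

\section{Preliminaries}

We assume $\varepsilon<1$ and that $n$ is sufficiently large. Implicit constants may depend on $q,t,\varepsilon$. Put
\[
k=2t,\qquad \gamma=\frac{\varepsilon}{10k},\qquad \lambda=\ceil{\log_2\log_2n}.
\]
Intervals consist of integers, and $\nz M=\{0,\ldots,M-1\}$.
We use two known facts to pass from sketches to codes.

\begin{lemma}[{\cite[Lemmas 3 and 10, Remark 3.1]{XC26}}]\label{lem:known}
\leavevmode
\begin{enumerate}
\item[(a)] If $|x|=|x'|$ and $|z|=|z'|$, then both $\distE(x,x')$ and $\distE(z,z')$ are at most $\distE(xz,x'z')$.
\item[(b)] For every $h\ge1$, a $t$-edit-correcting code with $q^h$ words and length $h+O(\log(h+1))$ can be tabulated in $O(q^h(h+1)^{2t+2})$ time.
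\end{enumerate}
\end{lemma}

Let $\nu(z)$ be the exponent of the largest power of two dividing $z\ge1$.
A nonempty finite interval $I$ of positive integers has a unique element $\tp(I)$ maximizing $\nu$. Two properties follow from uniqueness.
\begin{itemize}
\item[(T1)] If $I\subseteq I'$, then $\tp(I')=\tp(I)$ or $\nu(\tp(I'))>\nu(\tp(I))$.
\item[(T2)] If $z=\tp(I)$ and $s\in I$, then $|z-s|<2^{\nu(z)}$. Thus $s$ and $\nu(z)$ leave at most two choices for $z$.
\end{itemize}

\subsection{Markers}

We place each $x\in\cA^n$ in positions $n+1,\ldots,2n$ and fill all other integer positions with a new blank symbol.
Let $b$ be a power of two. It is chosen in Section~\ref{sec:address} and satisfies $b=n^{o(1)}$.
Position $i$ is \emph{periodic} if $x_{[i-2b,i+2b]}$ has a period at most $b$, and \emph{aperiodic} otherwise.
The following form of a standard construction is proved in Appendix~\ref{app:markers}.

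\begin{lemma}[Markers]\label{lem:markers}
There is a positive integer $c_0$, depending only on $q$, such that the following holds with $R=c_0\lambda b$.
In $n^{1+o(1)}$ time one can compute a set of aperiodic positions of $x$, called \emph{markers}, such that:
\begin{enumerate}
\item[(a)] distinct markers are more than $b$ apart;
\item[(b)] every aperiodic position is within $2b$ of a marker;
\item[(c)] whether $i$ is a marker depends only on the word $x_{[i-R,i+R]}$.
\end{enumerate}
\end{lemma}

To avoid boundary cases, we list $\floor{n/2}$, then the markers, and then $3n,3n+2b,3n+4b,\ldots$ as one sequence of \emph{points} $\tau_0<\tau_1<\cdots$. We often refer to a point by its index.

\subsection{Comparing two words}\label{sec:compare}

In all comparisons below, $x,x'\in\cA^n$ satisfy $\distE(x,x')\le k$, and we fix an alignment of cost at most $k$.
The \emph{location} of an edit is the position of $x$ that it deletes or substitutes, or the position before which it inserts.
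There are at most $k$ locations. Each maximal interval free of locations is copied into $x'$ with a shift of absolute value at most $k$, and the shift is zero on the two infinite intervals.

A point of $x$ is \emph{intact} if it is farther than $R$ from every location.
By Lemma~\ref{lem:markers}(c), its image is a point of $x'$, called its \emph{partner}. Taking partners preserves order.
All other points of $x$ and $x'$ are \emph{affected}. They lie within $2R$ of a location, so each word has at most
\[
u=k(4c_0\lambda+2)=O(\lambda)
\]
of them. Consequently:
\begin{itemize}
\item[(C)] Replacing two intact points by their partners changes the difference of their indices by at most $u$, and their distance by at most $2k\le u$. Neither changes if no location lies between them.
\end{itemize}
A range of indices is \emph{undisturbed} if its points are intact and no location lies between them.
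For a location $e$, let $\iota(e)=\min\{i:\tau_i\ge e\}$. Since $ub>R$, a range at distance more than $u$ from every $\iota(e)$ is undisturbed.

\section{Stable addresses}

\subsection{Selecting one point}\label{sec:select}

We first select a point near a target index $\zeta$ when indices are known only up to an error $\delta$ and positions only up to an error $\psi$.
Let $V,\Delta,\Psi$ be positive integers with $6V\Psi\le b$, and put
\[
W=2\Delta+2,\qquad Z=(2V+1)W.
\]
The \emph{zone} of $\zeta\ge Z$ is the index range $[\zeta-Z,\zeta+Z]$. In every use, its points are at most $n^2$.

\begin{definition}[Selection rule]
For $|\delta|\le\Delta$, $|\psi|\le\Psi$ and $1\le s\le 2V$, let
\[
I(s)=[\tau_{\zeta+\delta-sW}+\psi,\ \tau_{\zeta+\delta+sW}+\psi],\qquad \eta(s)=\nu(\tp(I(s))).
\]
Given $v\in\nz V$, put
\[
\eta=\tp\bigl([\eta(V-v),\ \eta(V+1+v)]\bigr).
\]
Let $Y$ be the closed interval between consecutive multiples of $2^{\eta+1}$ that contains $I(V-v)$.
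Let $g$ be the least multiple of $2^\eta$ in $Y\cap I(V+1+v)$. Define
\[
\sel_v(\zeta,\delta,\psi)=\min\{i:\tau_i+\psi\ge g+3v\Psi\}.
\]
\end{definition}

The intervals $I(s)$ increase with $s$ and contain an even number, so $\eta$ is defined.
The interval $I(V-v)$ contains no multiple of $2^{\eta+1}$, so $Y$ exists and is unique.
The interval $I(V+1+v)$ contains a multiple of $2^\eta$ and meets $Y$, so $g$ exists.
Note that the rule uses $\zeta$ and $\delta$ only through their sum.

\begin{lemma}[Selection]\label{lem:select}
Fix the points and $\zeta$.
\begin{enumerate}
\item[(a)] The selected index and the index before it lie in the zone of $\zeta$.
\item[(b)] Over all $(v,\delta,\psi)$, only $O(\lambda)$ different indices are selected.
\item[(c)] For all but $O(\lambda)$ values of $v$, the selected index does not depend on $(\delta,\psi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le s\le2V$, let
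\[
I^*(s)=[\tau_{\zeta-(s+1/2)W},\ \tau_{\zeta+(s+1/2)W}],\qquad \eta^*(s)=\nu(\tp(I^*(s))).
\]
Since $W/2=\Delta+1$ and points are more than $\Psi$ apart, $I^*(s-1)\subseteq I(s)\subseteq I^*(s)$ for all $(\delta,\psi)$.
Hence the intervals $\Lambda_v=[\eta^*(V-v),\eta^*(V+v)]$, for $0\le v\le V$, satisfy
\[
\eta^*(V)\in\Lambda_v\subseteq[\eta(V-v),\eta(V+1+v)]\subseteq\Lambda_{v+1}\subseteq[1,2\log_2n]\qquad(v\in\nz V).
\]
On the last interval, $\nu$ takes $O(\lambda)$ values.
By (T2), $\eta$ therefore takes $O(\lambda)$ values in total.
By (T1), $\tp(\Lambda_v)=\tp(\Lambda_{v+1})$ for all but $O(\lambda)$ values of $v$, and for these $v$ the value of $\eta$ is independent of $(\delta,\psi)$.

The interval $Y$ is determined by $\eta$, because it has $\tau_\zeta$ in its interior. It contains three multiples of $2^\eta$, so there are $O(\lambda)$ candidates for $g$ in total.
Whether a candidate belongs to $I(V+1+v)$ is independent of $(\delta,\psi)$ unless it lies in $I^*(V+1+v)\setminus I^*(V+v)$. For each candidate this happens for at most one $v$.
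Thus $g$ is independent of $(\delta,\psi)$ for all but $O(\lambda)$ values of $v$.

Finally, fix a candidate $g$. We select the first point at or after $g+3v\Psi-\psi$.
This threshold lies in $[g-\Psi,g+3V\Psi]$, which has length at most $b$ and so contains at most one point. There are therefore at most two outcomes, proving (b).
For different $v$ the threshold ranges over disjoint intervals, so the outcome depends on $\psi$ for at most one $v$, proving (c).
Part (a) holds because the chosen $g$ lies in $I^*(2V)$ and the threshold is within $b$ of it.
\end{proof}

\subsection{Linking the anchors}\label{sec:chain}

We now apply the rule to a sequence of equally spaced targets.
The parameters are positive integers $N,M,J,V,C$ with $N<M^J$. Put $\Delta=JMV+u$, let $Z$ be as above, and put $K=4CZ$.
For $v\in\nz V$, define the rounding
\[
\langle z\rangle_v=V\floor{(z+v)/V},\qquad\text{so that}\quad|\langle z\rangle_v-z|<V.
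\]
For $1\le m\le N$, let $m^-$ be obtained by decreasing the lowest nonzero base-$M$ digit of $m$ by one. We call $(m^-,m)$ a \emph{link}.
Every $m$ is joined to $0$ by at most $JM$ links. For each $j$, at most $J$ links satisfy $m^-<j\le m$, one for each digit position.

\begin{construction}[A run]\label{con:run}
The input is a start index $a_0$, an integer estimate $p_0$ of $\tau_{a_0}$, and a pair $(v,c)\in\nz V\times\nz C$.
Put $r_0=0$. For $m=1,\ldots,N$, compute
\begin{align*}
\zeta_m&=a_0+mK+4cZ,\\
a_m&=\sel_v\bigl(\zeta_m,\ a_{m^-}-a_0-r_{m^-},\ p_{m^-}-\tau_{a_{m^-}}\bigr),\\
r_m&=r_{m^-}+\langle a_m-a_{m^-}\rangle_v,\\
p_m&=p_{m^-}+\langle\tau_{a_m}-\tau_{a_{m^-}}\rangle_v.
\end{align*}
The \emph{anchors} are $a_0,\ldots,a_N$, and $p_m$ is the \emph{estimate} at $a_m$.
\end{construction}

We only consider inputs with $|p_0-\tau_{a_0}|+JMV+2k\le\Psi$. Following the links gives
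\begin{equation}\label{eq:drift}
|a_m-a_0-r_m|\le JMV=\Delta-u,\qquad |p_m-\tau_{a_m}|\le|p_0-\tau_{a_0}|+JMV\le\Psi-2k.
\end{equation}
Thus all calls to the selection rule are valid.
By Lemma~\ref{lem:select}(a), the anchors increase, consecutive anchors differ by less than $2K$, and $a_N\ge a_0+(N-1)K$. All zones lie in $[a_0,a_0+(N+1)K]$.

A run on $x$ is \emph{preserved} if its anchors are intact and the run on $x'$ from the partner of $a_0$, with the same $(p_0,v,c)$, returns their partners and the same estimates.

\begin{lemma}[Stability of a run]\label{lem:run}
Fix $x$ and $a_0$.
\begin{enumerate}
\item[(a)] Any range of $O(K)$ indices contains $O(C\lambda)$ indices that are anchors for some $(p_0,v,c)$.
\item[(b)] Suppose that $a_0$ is intact. There is a set of pairs $(v,c)$, independent of $p_0$ and of density at most
\[
k/C+O(J\lambda^3/V),
\]
outside which the run is preserved. It is empty if every $\iota(e)$ is farther than $u$ from $[a_0,a_0+(N+1)K]$.
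\end{enumerate}
\end{lemma}

\begin{proof}
Over all $(m,c)$, the targets $\zeta_m$ are distinct elements of $a_0+4Z\mathbb Z$. A range of $O(K)$ indices meets $O(C)$ of their zones, so (a) follows from Lemma~\ref{lem:select}(a,b).

For (b), note that $u<Z$, so each $\iota(e)$ is within $Z+u$ of at most one of these targets. After excluding at most $k$ values of $c$, all zones of the run are undisturbed. Fix such a $c$.
Call a link $(m^-,m)$ \emph{exposed} if a location lies between the zones of $\zeta_{m^-}$ and $\zeta_m$, where for $m^-=0$ the first zone is replaced by $a_0$. At most $kJ$ links are exposed.

For each exposed link, exclude the $O(\lambda)$ values of $v$ in Lemma~\ref{lem:select}(c) for $\zeta_m$.
Over all $(p_0,v)$, the pair $(a_{m^-},a_m)$ has $O(\lambda^2)$ possible values.
For each of them, and for both $z=a_m-a_{m^-}$ and $z=\tau_{a_m}-\tau_{a_{m^-}}$, also exclude the at most $2u$ values of $v$ for which $\langle\cdot\rangle_v$ is not constant on $[z-u,z+u]$.
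In total we have excluded $O(J\lambda^3)$ values of $v$.

For any remaining $v$, we show by induction on $m$ that the run on $x'$ returns the partner of $a_m$ and the same $r_m,p_m$.
Let $(\delta,\psi)$ be the last two arguments of the selection at step $m$ on $x$.
The zone of $\zeta_m$ is undisturbed, so its partners are consecutive points of $x'$ with a common shift.
By induction, (C), and Lemma~\ref{lem:select}(a), the run on $x'$ selects the partner of $\sel_v(\zeta_m,\delta',\psi')$ for some
\[
|\delta'-\delta|\le u,\qquad|\psi'-\psi|\le2k.
\]
These arguments are valid by \eqref{eq:drift}.
If the link is not exposed, then (C) gives $(\delta',\psi')=(\delta,\psi)$, and the two differences being rounded are unchanged.
If it is exposed, our exclusions ensure that the selection is the same, and that the two differences, which change by at most $u$, round to the same values. This completes the induction.

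Under the last hypothesis of (b), all zones are undisturbed and no link is exposed, so nothing is excluded.
\end{proof}

\subsection{From anchors to addresses}\label{sec:address}

We use three phases of runs, with successively closer anchors.

\paragraph{Setting up the parameters.}
From now on, $V=\ceil{(\log_2n)^{2/3}}$. Phase $j$ has the following parameters, and $K_j$ denotes its value of $K$.
\begin{center}
\begin{tabular}{cccccc}
\toprule
$j$&$J_j$&$M_j$&$V_j$&$C_j$&$N_j$\\
\midrule
1&$\lceil\sqrt{\log_2n}\,\rceil+1$&$2^{J_1}$&$V$&$\lambda$&$n$\\
2&$\ceil{\log_2K_1}$&$2$&$V$&$\lambda^3$&$\ceil{2K_1/K_2}+1$\\
3&$\ceil{\log_2K_2}$&$2$&$\lambda^{11}$&$\lambda^7$&$\ceil{2K_2/K_3}+1$\\
\bottomrule
\end{tabular}
\end{center}
Then
\[
K_1=2^{\Theta(\sqrt{\log n})},\qquad K_2=(\log n)^{\Theta(1)},\qquad K_3=\lambda^{O(1)}.
\]
In particular, $J_1,J_2=O(\sqrt{\log n})$, $J_3=O(\lambda)$, and $N_j<M_j^{J_j}$.
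For $j=2,3$, a run of phase $j$ has its last anchor at least $2K_{j-1}$ indices after its start, and $(N_j+1)K_j\le3K_{j-1}$.
None of these parameters depends on $b$. Put
\[
\Psi=2k+\sum_{j=1}^3J_jM_jV_j,
\]
let $b$ be the least power of two with $b\ge6V\Psi$, and put $E=\ceil{k/\gamma}$ and $L=10RE$. Thus $b,R,L=2^{O(\sqrt{\log n})}$.

A \emph{variant} is a tuple
\[
\omega=(v,v_3,c_1,c_2,c_3,o)\in\Omega:=\nz V\times\nz{V_3}\times\nz{C_1}\times\nz{C_2}\times\nz{C_3}\times\nz E.
\]
The three phases use the pairs $(v,c_1)$, $(v,c_2)$ and $(v_3,c_3)$. Because the first two share $v$, we have
\begin{equation}\label{eq:variants}
|\Omega|=(\log n)^{2/3}\lambda^{O(1)}=o(\log n).
\end{equation}

\begin{construction}[Addresses]\label{con:address}
Fix a variant and a marker $\tau_i$.
Run phase 1 from index $0$ with estimate $\tau_0$, and let $\alpha_1$ be its last anchor that is at most $i$.
For $j=2,3$, run phase $j$ from $\alpha_{j-1}$ with the estimate obtained there, and let $\alpha_j$ be the last anchor of this run that is at most $i$.
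If $p$ is the estimate at $\alpha_3$, put $\pi(i)=p+\tau_i-\tau_{\alpha_3}$. The \emph{address} of the marker is
\[
\floor{\frac{\pi(i)+3v\Psi+10Ro}{L}}.
\]
\end{construction}

We have $i-\alpha_j<2K_j$ for each $j$. By \eqref{eq:drift}, $|\pi(i)-\tau_i|\le\Psi-2k$, so $\pi(i)+3v\Psi$ is within $b/2$ of $\tau_i$.
As markers are more than $b$ apart, this gives the following properties.
\begin{itemize}
\item[(A1)] Addresses are nondecreasing and lie in $[1,n]$. A marker $\tau$ with address $a$ satisfies $|\tau-aL|<2L$.
\item[(A2)] If markers $\tau,\tau'$, possibly of different words, have addresses $a,a'$ in the same variant, then $|\tau'-\tau-(a'-a)L|<2L$.
\item[(A3)] Fix the word and $o$. Over the remaining coordinates of $\omega$, each marker has at most two addresses. For each $s$, there are at most two possibilities for the first marker with address at least $s$, counting ``none'' as a possibility.
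\end{itemize}

Given $x$, $x'$ and their alignment, call a variant \emph{clean} if
\begin{enumerate}
\item[(i)] every intact marker has the same address as its partner, and
\item[(ii)] for each location, all markers of $x$ and $x'$ within $2R$ of it have one common address.
\end{enumerate}

\begin{lemma}[Stable addresses]\label{lem:stable}
At least $(1-2\gamma)|\Omega|$ variants are clean.
\end{lemma}

\begin{proof}
For $j=2,3$, let $S_j$ be the set of indices within $4K_{j-1}$ of some $\iota(e)$ that start a run of phase $j$ on $x$ in at least one variant.
Lemma~\ref{lem:run}(a) gives $|S_2|=O(C_1\lambda)=O(\lambda^2)$.
An element of $S_3$ is an anchor of a phase-2 run whose start is within $3K_1+4K_2\le4K_1$ of some $\iota(e)$, and hence lies in $S_2$.
Therefore $|S_3|=O(|S_2|C_2\lambda)=O(\lambda^6)$.

Apply Lemma~\ref{lem:run}(b) to the start $0$ in phase 1, and to every intact start in $S_j$ in phase $j$.
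These starts and their exceptional sets do not depend on the variant. By a union bound, the fraction of variants excluded is
\[
O\!\left(\frac1\lambda+\frac{J_1\lambda^3}{V}\right)
+O(\lambda^2)\left(\frac1{\lambda^3}+\frac{J_2\lambda^3}{V}\right)
+O(\lambda^6)\left(\frac1{\lambda^7}+\frac{J_3\lambda^3}{\lambda^{11}}\right)=o(1).
\]
In any remaining variant, all runs in Construction~\ref{con:address} are preserved.
Indeed, by induction on the phase, every start is intact and has the same estimate as its partner. A start outside $S_j$ is covered by the last sentence of Lemma~\ref{lem:run}.

It follows that an intact marker $\tau_i$ and its partner use corresponding anchors $\alpha_3$ with equal estimates.
By (C), they have the same value of $\pi$ unless a location $e$ lies between $\tau_{\alpha_3}$ and $\tau_i$.
In that case $i\in[\iota(e),\iota(e)+2K_3]$, and both values of $\pi$ are within $\Psi$ of $\tau_i$.
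The two addresses can then differ only if $\tau_i+3v\Psi+10Ro$ is within $\Psi$ of a multiple of $L$.
For given $i$ and $o$ this holds for at most one $v$. Excluding a further fraction $O(K_3/V)=o(1)$ thus ensures (i).

Condition (ii) holds if no number of the form $aL-10Ro$ is within $3R$ of a location. Each location rules out at most one $o\in\nz E$, so this excludes a fraction at most $k/E\le\gamma$.
\end{proof}

\section{The sketch and the edit code}

\subsection{Features}

We first give each marker $\tau$ a short \emph{color}, which does not depend on the variant.
Its \emph{context} is $w=x_{[\tau-2b,\tau+2b]}$, read as an integer in base $q+1$.
Consider all other words $w'$ of this length that are within $k$ edits of a substring of $x_{[\tau-3L,\tau+3L]}$.
Let $p$ be the least prime dividing none of the differences $w-w'$. The color is $(p,w\bmod p)$.

There are $L^{O(1)}$ such differences, each with $O(b)$ prime factors, so $p=L^{O(1)}$. The color depends only on $x_{[\tau-3L,\tau+3L]}$.
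If a marker of $x'$ within $2L$ of $\tau$ has the same color as $\tau$, then it has the same context, since otherwise its context would be one of the words $w'$.

\begin{definition}[Features]
Fix a variant $\omega$. The \emph{cell} $a$ is the set of markers with address $a$.
A \emph{feature} is a pair consisting of a \emph{site} in $[1,n]$ and a \emph{tag}. The set $\cF_\omega(x)$ contains the following features, whose tags also record their kind.
\begin{itemize}
\item Each nonempty cell $a$ gives a \emph{cell feature} with site $a$. Its tag lists, in order, the colors of the markers in the cell and the distances between consecutive ones. Its \emph{extent} is $\{a\}$.
\item Each two consecutive nonempty cells $a<a'$ give a \emph{gap feature} with site $\tp([a+1,a'])$. Its tag is the distance from the last marker of $a$ to the first marker of $a'$, modulo $4L$. Its \emph{extent} is $[a,a']$.
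\end{itemize}
The \emph{scale} of a feature is the diameter of its extent.
\end{definition}

A cell has $O(L/b)=O(\lambda)$ markers, so the tags belong to a fixed set of size $L^{O(\lambda)}=n^{o(1)}$.
Distinct gap features of a word have distinct sites. By (T2), a feature with site $z$ satisfies
\begin{equation}\label{eq:site}
|z-s|\le2^{\nu(z)}\ \text{ for all $s$ in its extent},\qquad\text{and its scale is at most }2^{\nu(z)+1}.
\end{equation}
This is the reason for placing gap features at dyadic sites: any address in a long gap determines its site up to $O(\log n)$ choices.

Suppose that $x$ and $x'$ have the same cell features in some variant. They then have equally many markers, and their $i$-th markers have the same color and address.
By (A2), these markers are less than $2L$ apart, so corresponding distances between consecutive markers differ by less than $4L$. Hence:
\begin{itemize}
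\item[(F)] If the cell features agree, then corresponding distances between consecutive markers differ exactly where the corresponding gap features differ.
\end{itemize}

Let $D_\omega=\cF_\omega(x)\mathbin{\triangle}\cF_\omega(x')$. The extent of an element of $D_\omega$ is taken in the word in which it occurs.

\begin{lemma}[Features distinguish confusable words]\label{lem:nonempty}
If $x\ne x'$, then $D_\omega\ne\emptyset$ for every $\omega$.
\end{lemma}

\begin{proof}
Suppose that $D_\omega=\emptyset$. By (F), some translate $y$ of $x'$ has the same markers as $x$. Corresponding markers have equal colors, and hence equal contexts.
By Lemma~\ref{lem:markers}(b), $x$ and $y$ agree at every position that is aperiodic in either word.

If they differ, let $i$ be the first position where they do. Their windows $[i-2b,i+2b]$ have periods $d,d'\le b$, respectively, so
\[
x_i=x_{i-d}=y_{i-d}=y_{i-d-d'}=x_{i-d-d'}=x_{i-d'}=y_{i-d'}=y_i,
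\]
a contradiction. Thus $x=y$. The blanks force the translation to be zero, so $x=x'$.
\end{proof}

\subsection{Difference patterns}

For a location $e$, put $s_e=\floor{e/L}$. A feature is \emph{attached} to $e$ if its extent contains an address within $6$ of $s_e$. Put $U=520kE$, a constant.

\begin{lemma}[Differences are local]\label{lem:local}
If $\omega$ is clean, every element of $D_\omega$ is attached to a location. The union of $D_\omega$ over all clean $\omega$ has at most $U$ elements.
\end{lemma}

\begin{proof}
Call $a$ \emph{remote} if $|a-s_e|\ge7$ for every $e$.
By (A1), a marker of either word with a remote address is farther than $4L$ from every location.
By cleanliness, the markers in a remote cell of $x'$ are therefore exactly the partners of those in the same cell of $x$. They have the same colors and distances, so the cell features agree.

If all of $[a,a']$ is remote, then $a,a'$ are consecutive nonempty cells in one word exactly when they are in the other. A location $e$ between these cells would have $s_e\in[a-2,a'+2]$, which is impossible. Their gap features thus agree by (C). This proves the first claim.

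For the second, fix a word, $o$, and an address $s$. By (A3), at most four cell features with extent $\{s\}$ occur over all variants with this $o$.
A gap whose extent contains $s$ ends at the first marker with address at least $s$, or at the first with address at least $s+1$. This leaves four choices for its two markers and four for their addresses.
So at most $20$ features have $s$ in their extent. There are two words, $E$ values of $o$, and at most $13k$ relevant addresses.
\end{proof}

To save one in the coefficient, we also need different variants to detect the difference at about the same scale. For $x\ne x'$, let $g_\omega$ be the least scale of an element of $D_\omega$.

\begin{lemma}[Agreement of scales]\label{lem:scale}
Suppose that $x\ne x'$ and that the locations are pairwise more than $3L$ apart. Then $g_\omega\le g_{\omega'}+4$ for all clean $\omega,\omega'$.
\end{lemma}

\begin{proof}
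We may assume $g_\omega>4$. Then the cell features agree in $\omega$, so the $i$-th markers of the two words have equal colors.
By (F) and (A2), corresponding distances between consecutive markers are equal unless both exceed $(g_\omega-2)L$.

Consider the affected markers near one location, in both words. In $\omega$ they lie in one cell, which by (A2) contains no affected marker of another location.
This cell has equally many markers in both words, and its intact markers correspond to their partners. Hence the two words have equally many affected markers at each location.
Matching the $i$-th markers therefore matches each intact marker with its partner, and each affected marker with an affected marker of the same location.
Since $\omega'$ is clean, the $i$-th markers also have equal addresses in $\omega'$.

A distance exceeding $(g_\omega-2)L>2L$ cannot occur inside a cell. So the cell features agree in $\omega'$ as well. By (A2), every differing gap feature has scale greater than $g_\omega-4$.
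\end{proof}

For $s\in[1,n]$, define
\[
\cN(s)=\{z\in[1,n]:|z-s|\le20\cdot2^{\nu(z)}\}.
\]
This set has $O(1)$ elements for each value of $\nu$, so $|\cN(s)|=O(\log n)$.

\begin{definition}[Patterns]
A \emph{pattern} is a family $P=(P_\omega)_{\omega\in G}$ of nonempty sets of features, where $G\subseteq\Omega$, $|G|\ge(1-2\gamma)|\Omega|$, and $|\bigcup_\omega P_\omega|\le U$.
It is \emph{pinned} at $z\in[1,n]$ if, for some $s_2,\ldots,s_k\in[1,n]$, all its sites lie in
\[
\cN(z)\cup\cN(s_2)\cup\cdots\cup\cN(s_k).
\]
It is \emph{admissible} if every $P_\omega$ contains a feature at whose site $P$ is pinned.
\end{definition}

To specify a pattern pinned at $z$, choose $s_2,\ldots,s_k$, then at most $U$ of the $n^{o(1)}$ available features, and then a subset of these for each variant.
By \eqref{eq:variants}, the number of patterns pinned at $z$ is at most
\begin{equation}\label{eq:count}
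n^{k-1}\cdot n^{o(1)}\cdot2^{U|\Omega|}\le Q:=n^{k-1+\gamma}.
\end{equation}
In particular, there are at most $nQ$ admissible patterns, and they can be listed in polynomial time.

\begin{lemma}[Confusable words give admissible patterns]\label{lem:admissible}
If $x\ne x'$ and $G$ is the set of clean variants, then $(D_\omega)_{\omega\in G}$ is an admissible pattern.
\end{lemma}

\begin{proof}
It is a pattern by Lemmas~\ref{lem:stable}, \ref{lem:nonempty} and~\ref{lem:local}.
By \eqref{eq:site}, the site $z$ of a feature attached to $e$ satisfies $|z-s_e|\le2^{\nu(z)}+6$. It thus belongs to $\cN(s)$ whenever $|s-s_e|\le4$.

If there are fewer than $k$ locations, or two of them are within $3L$, then $k-1$ sets $\cN(s)$ contain all the sites. The pattern is then pinned everywhere.

Otherwise, fix $\omega\in G$. Take an element of $D_\omega$ of scale $g_\omega$, with site $z_0$, and a location $e$ to which it is attached.
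Let $z$ be the site of any element of any $D_{\omega'}$, $\omega'\in G$, that is attached to $e$.
Lemma~\ref{lem:scale} and \eqref{eq:site} give $g_\omega\le2^{\nu(z)+1}+4$. Both extents come within $6$ of $s_e$, so
\[
|z-z_0|\le2^{\nu(z)}+12+g_\omega\le19\cdot2^{\nu(z)}.
\]
Thus $\cN(z_0)$ contains all sites attached to $e$. The other $k-1$ locations account for the remaining sites, so the pattern is pinned at $z_0$.
\end{proof}

\subsection{Hashing and redundancy}

Put
\[
h=\ceil{\frac{(k-1+2\gamma)\log_2n}{(1-2\gamma)|\Omega|}}.
\]
We assign to each possible feature $f$ a \emph{row} $(H_\omega(f))_{\omega\in\Omega}$ of vectors in $\F_2^h$.
A pattern $(P_\omega)_{\omega\in G}$ is \emph{undetected} if $\sum_{f\in P_\omega}H_\omega(f)=0$ for every $\omega\in G$.

A feature at a site with large $\nu$ can occur in many more than $Q$ patterns, so the symmetric local lemma does not apply directly. We therefore resample only features at which a pattern is pinned.

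\begin{lemma}[Hash construction]\label{lem:hash}
In deterministic polynomial time, one can find rows for which no admissible pattern is undetected.
\end{lemma}

\begin{proof}
For each admissible $P$ and each of its variants $\omega$, fix a \emph{pivot} $f_\omega(P)\in P_\omega$ at whose site $P$ is pinned.
Let $\ell=\ceil{2/\gamma}$, and give each feature a list of $\ell$ independent uniform rows. Each feature starts with its first row.
Perform at most $\ell$ rounds. In each round, find all undetected admissible patterns, and stop if there are none. Between rounds, every feature that is a pivot of one of these patterns advances to its next row.

Suppose that a pattern $P^{(\ell)}$ is undetected in round $\ell$.
If $P^{(r)}$ is undetected in round $r>1$, then one of its features advanced after round $r-1$. Otherwise it was already undetected in that round, and its own pivots would have advanced.
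So some $P^{(r-1)}$, undetected in round $r-1$, has a pivot among the features of $P^{(r)}$.
We obtain a \emph{witness}: a sequence $P^{(1)},\ldots,P^{(\ell)}$, with a row number for each feature of each pattern, in which the rows used by the pivots of $P^{(r)}$ are not used by any later pattern.

By \eqref{eq:count}, there are at most $nQ$ choices for $P^{(\ell)}$, and at most $UQ$ choices for each preceding pattern. There are at most $\ell^{U\ell}$ choices of row numbers. Hence there are $O(nQ^\ell)$ possible witnesses.

A fixed witness imposes one equation in $\F_2^h$ for each pair $(r,\omega)$ with $\omega$ a variant of $P^{(r)}$.
This equation contains the $\omega$-component of the row used by $f_\omega(P^{(r)})$. That component occurs in no other equation of round $r$ or later.
The system is therefore triangular, and it holds with probability at most
\[
2^{-h(1-2\gamma)|\Omega|\ell}\le n^{-(k-1+2\gamma)\ell}.
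\]
Thus the procedure fails with probability $O(n^{1-\gamma\ell})=o(1)$.

A witness involves at most $U\ell$ rows, so $U\ell$-wise independence of the rows suffices.
There are $n^{1+o(1)}$ rows, each of $h|\Omega|=O(\log n)$ bits.
They can be generated by evaluating a random polynomial of degree less than $U\ell$ over a binary field of size $n^{O(1)}$ and truncating the values.
Since $U\ell$ is constant, we can try all such polynomials in polynomial time.
\end{proof}

\begin{construction}[The sketch]\label{con:sketch}
With the rows of Lemma~\ref{lem:hash}, define
\[
\sk(x)=\Bigl(\sum_{f\in\cF_\omega(x)}H_\omega(f)\Bigr)_{\omega\in\Omega}.
\]
\end{construction}

Since $(k-1+2\gamma)/(1-2\gamma)\le k-1+2\gamma+4k\gamma\le k-1+\varepsilon/2$, the length of the sketch is
\begin{equation}\label{eq:length}
h|\Omega|\le(k-1+\varepsilon/2)\log_2n+|\Omega|\le(2t-1+\varepsilon)\log_2n.
\end{equation}

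\begin{remark}[Encoding time]\label{rem:time}
The setup consists of computing the parameters and the rows.
Afterwards, the markers take $n^{1+o(1)}$ time, and each color takes $L^{O(1)}=n^{o(1)}$ time.
In each of the $o(\log n)$ variants, phase 1 makes $n$ selections, and phases 2 and 3 make $n^{o(1)}$ selections per marker.
A selection takes $n^{o(1)}$ time, and there are $O(n)$ features to look up. Thus $\sk(x)$ is computed in $n^{1+o(1)}$ time on a random-access machine.
\end{remark}

\subsection{Decoding and correctness}

\begin{proof}[Proof of Theorem~\ref{thm:sketch}]
Suppose that $1\le\distE(x,x')\le2t$. The $\omega$-component of $\sk(x)+\sk(x')$ is $\sum_{f\in D_\omega}H_\omega(f)$.
By Lemmas~\ref{lem:admissible} and~\ref{lem:hash}, this is nonzero for some clean $\omega$. Hence $\sk(x)\ne\sk(x')$.
The length and the encoding time are given by \eqref{eq:length} and Remark~\ref{rem:time}.

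The receiver lists the $O(n^t)$ words of length $n$ within $t$ edits of $y$ and computes their sketches.
The list contains $x$, and all its members are within $2t$ edits of $x$. So $x$ is the only member with the received sketch, and it is found in $n^{t+1+o(1)}$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:code}]
Let $h_0=\ceil{(2t-1+\varepsilon/2)\log_qn}$. Lemma~\ref{lem:known}(b) gives, in polynomial time, a $t$-edit-correcting code with $q^{h_0}$ words and length
\[
\rho=h_0+O(\log\log n)\le(2t-1+\varepsilon)\log_qn.
\]
Put $m=n-\rho$, and apply Theorem~\ref{thm:sketch} with length $m$ and parameter $\varepsilon/2$.
The resulting sketch has at most $q^{h_0}$ possible values. Let $z(x)$ be the word of the short code indexed by $\sk(x)$, and encode $x\in\cA^m$ as $x\,z(x)$.

Suppose that $x\,z(x)$ and $x'z(x')$ are within $2t$ edits.
By Lemma~\ref{lem:known}(a), so are $z(x)$ and $z(x')$, which must then be equal. Thus $\sk(x)=\sk(x')$.
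The same lemma gives $\distE(x,x')\le2t$, so $x=x'$ by Theorem~\ref{thm:sketch}. The code therefore corrects $t$ edits.

To decode, list the $O(n^t)$ words of length $n$ within $t$ edits of the received word, and re-encode the first $m$ symbols of each. The transmitted codeword is the only one that is reproduced.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:markers}}\label{app:markers}

Start with all aperiodic positions, and thin them in stages $j=0,1,\ldots,\log_2b$. Before stage $j$, the surviving positions are more than $2^{j-1}$ apart.
Join two of them if their distance is at most $2^j$. Each has at most one neighbor on either side, so the graph is a union of paths.

Label $i$ by a binary encoding of $x_{[i-2b,i+2b]}$, which has $O(b)$ bits. Adjacent positions have different labels, because equal windows at distance at most $b$ would have a period at most $b$.
Now replace each label by the first index at which it differs from the label of the right neighbor, together with its own bit at that index. A position with no right neighbor uses the first index.
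Adjacent labels remain different. After three such steps \cite{CV86}, the labels take $O(\lambda)$ values.

Process these values in increasing order, keeping a position if none of its neighbors has been kept.
The kept positions are more than $2^j$ apart, and each discarded position is within $2^j$ of a kept one.
The decision at a position depends only on the survivors and their windows within distance $O(\lambda2^j)$, and is invariant under translation.

The markers are the survivors of the last stage, so (a) holds. Summing the two distance bounds over $j$ gives (b) and (c).
The computation takes $n(b\log n)^{O(1)}=n^{1+o(1)}$ time. \qed

\end{document}
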